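\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbf P}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\hD}{\widehat D}
\newcommand{\htau}{\widehat\tau}
\newcommand{\iic}{\mathrm{IIC}}

\begin{document}
\title[The Alexander--Orbach conjecture for every range]{The Alexander--Orbach conjecture holds for spread-out lattices of every range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge7$, and join two points of $\Z^d$ when their distance, in any norm with the symmetries of the cube, is at most $L$. We prove that, unless the result is the nearest-neighbor lattice, bond percolation on this graph satisfies the infrared bound and the triangle condition. Consequently its incipient infinite cluster has spectral dimension $4/3$. No largeness of $L$ is required. For $d\ge14$ we prove the triangle condition for every symmetric choice of edge probabilities. The proof uses a lace expansion with a single ladder diagram at each order.
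\end{abstract}

\maketitle

\section{Introduction}

This paper concerns critical percolation above six dimensions and the random walk on its incipient infinite cluster (IIC). Alexander and Orbach \cite{AO} predicted that this walk is back at its starting point at time $2n$ with probability $n^{-2/3+o(1)}$. Kozma and Nachmias \cite{KN} proved the prediction for large $d$, and for $d>6$ on lattices that are \emph{sufficiently} spread out. The restriction comes from the lace expansion, which needs a small parameter, and it is expected to be unnecessary. We remove it for all spread-out lattices.

Call a function, set or norm \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. A finite nonempty symmetric set $\Omega\subset\Z^d\setminus\{0\}$ defines a \emph{lattice}, in which $x$ and $y$ are adjacent when $x-y\in\Omega$. We call the lattice \emph{spread-out} if
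\[
\Omega=\{x\in\Z^d:0<\|x\|\le L\}\quad\text{for a symmetric norm, and}\quad |\Omega|>2d .
\]
Examples are the $\ell^\infty$ balls with $L\ge1$, the Euclidean balls with $L\ge\sqrt2$ and the $\ell^1$ balls with $L\ge2$. The smallest example has only nearest-neighbor and next-nearest-neighbor edges. IIC measures are defined in \eqref{iic} below.

\begin{theorem}\label{main}
Consider any spread-out lattice in dimension $d\ge7$, or any symmetric lattice in dimension $d\ge14$, and let $\prob_\iic$ be an IIC measure. Then, almost surely, the simple random walk on the cluster of the origin satisfies
\[
\lim_{n\to\infty}\frac{\log \mathbf p_{2n}(0,0)}{\log n}=-\frac23,\qquad
\lim_{r\to\infty}\frac{\log \mathsf h_r}{\log r}=3,\qquad
\lim_{n\to\infty}\frac{\log |W_n|}{\log n}=\frac23 .
\]
Here $\mathbf p_n$ is the transition probability, $\mathsf h_r$ is the mean time, given the cluster, to reach intrinsic distance $r$, and $W_n$ is the set visited by time $n$.
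\end{theorem}

The new part of the proof is the triangle condition on these lattices, which we state next. The step from there to Theorem \ref{main} follows \cite{KN} and \cite{BJKS}.

\subsection{The infrared bound}
A \emph{kernel} is a symmetric probability distribution $D$ on $\Z^d\setminus\{0\}$. For $0\le\beta\le1/\max D$, open each edge $\{x,y\}$ independently with probability $p(x-y)$, where $p=\beta D$. A lattice corresponds to the uniform distribution on $\Omega$. Let $\C(x)$ be the cluster of $x$, let $\beta_c$ be the critical parameter, and put
\[
\tau(x)=\tau_\beta(x)=\prob_\beta(0\lr x),\qquad \chi(\beta)=\sum_x\tau_\beta(x),\qquad \lambda(k)=1-\hD(k),
\]
where $\widehat f(k)=\sum_xf(x)e^{ik\cdot x}$. Recall that $\chi(\beta)$ is finite for $\beta<\beta_c$ \cite{AB} and diverges as $\beta\uparrow\beta_c$ \cite{AN}.

\begin{theorem}\label{ir}
Suppose that either
\begin{enumerate}
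\item[(a)] $d\ge7$ and $D$ is the kernel of a spread-out lattice, or
\item[(b)] $d\ge14$ and $D$ is an arbitrary kernel, of finite or infinite range.
\end{enumerate}
Then for all $\beta<\beta_c$ and all $k$,
\begin{equation}\label{irbound}
\beta\lambda(k)\,\htau_\beta(k)\le1.15 .
\end{equation}
Moreover the triangle condition holds: $\sum_{x,y}\tau_{\beta_c}(x)\tau_{\beta_c}(y-x)\tau_{\beta_c}(y)\le1.35$.
\end{theorem}

By the results of Aizenman and Newman \cite{AN} and Barsky and Aizenman \cite{BA}, the susceptibility, the percolation probability and the critical cluster volume therefore have their mean-field exponents in all these models.

By an \emph{IIC measure} we mean any weak subsequential limit, as $\beta\uparrow\beta_c$, of the size-biased measures
\begin{equation}\label{iic}
F\longmapsto \chi(\beta)^{-1}\,\E_\beta\big[|\C(0)|\one_F\big].
\end{equation}
This is one of the constructions of van der Hofstad and J\'arai \cite{HJ}.

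\subsection{Earlier work and remaining cases}
Hara and Slade \cite{HS} proved the triangle condition for the nearest-neighbor lattice in large dimension, and for $d>6$ when $L$ is large. Fitzner and van der Hofstad \cite{FH} gave a computer-assisted proof for the nearest-neighbor lattice with $d\ge11$. Handa, Kamijima and Sakai \cite{HKS} treated the body-centered cubic lattice for $d\ge9$. Duminil-Copin and Panis \cite{DP}, and then Duminil-Copin, Markar, Panis and Slade \cite{DMPS}, found an approach without the lace expansion, which again takes $L$ large. Blanc-Renaudie \cite{BR} showed that, for the $\ell^1$ ball of any given radius in $d>6$, mean-field decay of $\tau_{\beta_c}$ can in principle be certified by a finite computation whenever it is true. Random walk on the high-dimensional IIC, including long-range models, is studied further in \cite{HHH}.

We fall short of the full conjecture that every lattice with $d>6$ is mean-field. In particular, our estimates do not cover the nearest-neighbor lattice for $7\le d\le10$. Among the lattices defined by symmetric norms in $d>6$, these four are the only ones covered by neither Theorem \ref{ir} nor \cite{FH}. We also do not prove the pointwise estimate $\tau_{\beta_c}(x)\asymp|x|^{2-d}$. This is why we use \eqref{iic}, whereas \cite{KN} conditions on a connection to a distant point.

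\subsection{About the proof}
Like the expansion of \cite{HS}, ours repeatedly conditions on a cluster and then drops, by inclusion--exclusion, the requirement that the rest of the connection avoid it. The difference is that we do not wait for a pivotal edge. We cut the connection where it first enters the forbidden set. The result is an identity $\tau=\delta+K*\tau$ in which each term of $K$ is bounded by a single ladder.

Three features keep the constants small. First, only the terms of odd order can harm the infrared bound. Second, the two rails of the ladder leave the origin in a prescribed order, which gains a factor $1/2$ in the estimates at every order. Third, the displacement weight can be shared between the two rails, so the only weighted diagram needed is a closed bubble. An inequality of Stroock--Varopoulos type bounds that bubble by one third of an open triangle.

It remains to estimate a few random walk integrals uniformly over infinitely many kernels. Convexity reduces this to a short table of simple random walk quantities.

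\subsection{Organization and notation}
Section \ref{sec:ao} deduces Theorem \ref{main} from Theorem \ref{ir}. Section \ref{sec:ladder} proves Theorem \ref{ir}, assuming the random walk estimates of Section \ref{sec:rw}.

Integrals are over $[-\pi,\pi]^d$ with normalized Lebesgue measure, and $\delta$ is the indicator of the origin. We write $\tau^S(v,x)$ for the probability that $v$ and $x$ are joined by an open path with no vertex in $S$. It vanishes if $v\in S$. We use the van den Berg--Kesten (BK) inequality \cite{BK} freely.

\section{From the triangle condition to the random walk}\label{sec:ao}

Let $B(r)$ be the intrinsic ball of radius $r$ around $0$, and let $\partial B(r)$ be the set of vertices at intrinsic distance exactly $r$. Let $R(r)$ be the effective resistance between $0$ and $\partial B(r)$, with $R(r)=\infty$ if $\partial B(r)$ is empty. Under the triangle condition, \cite[Theorem 1.2]{KN} gives the first two of the estimates
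\begin{equation}\label{kn}
\E_{\beta_c}|B(r)|\le Cr,\qquad \prob_{\beta_c}(\partial B(r)\ne\emptyset)\le \frac Cr,\qquad
\prob_{\beta_c}(R(r)\le r/\theta)\le \frac C{\theta r}\quad(\theta>1).
\end{equation}
The third is derived from the first two in the proof of \cite[Lemma 2.6]{KN}.

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorems 1.5 and 1.6]{BJKS}, in the form of \cite[Theorem 2.1]{KN}, it is enough to show that for all $\theta>1$ and large $r$,
\begin{equation}\label{bjks}
\prob_\iic\big(r^2/\theta\le|B(r)|\le\theta r^2,\ R(r)\ge r/\theta\big)\ge1-C\theta^{-1/2}.
\end{equation}
We adapt \cite[\S2]{KN}. If $z\in B(r)$ and $0\lr x$, then some vertex $y$ is joined to $0$, $z$ and $x$ by disjoint paths, the first two of length at most $r$. By BK,
\[
\E_\beta\big[|B(r)||\C(0)|\big]\le(\E_\beta|B(r)|)^2\chi(\beta).
\]
Hence $\E_\iic|B(r)|\le Cr^2$, and Markov's inequality gives the upper volume bound in \eqref{bjks}.

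Next explore the cluster level by level. Let $j$ be a bounded stopping level and $F$ an event determined by the exploration up to level $j$. The conditional mean of $|\C(0)|$ given this exploration is at most $|B(j)|+|\partial B(j)|\chi(\beta)$. Dividing by $\chi(\beta)$ and letting $\beta\uparrow\beta_c$ gives
\begin{equation}\label{stop}
\prob_\iic(F)\le\E_{\beta_c}\big[|\partial B(j)|\one_F\big].
\end{equation}
If $|B(r)|<r^2/\theta$, then some level in $[r/2,r]$ has at most $2r/\theta$ vertices. Stopping at the first such level, \eqref{stop} and \eqref{kn} bound the probability of this by $C/\theta$.

Finally, choose a deterministic $j\in[r,2r]$ with $\E_\iic|\partial B(j)|\le Cr$. Then
\[
\prob_\iic(R(r)\le r/\theta)\le\prob_\iic\big(|\partial B(j)|>r\sqrt\theta\big)+r\sqrt\theta\;\prob_{\beta_c}(R(r)\le r/\theta)\le C\theta^{-1/2}.\qedhere
\]
\end{proof}

\section{The ladder expansion}\label{sec:ladder}

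Until the last paragraph of this section, $D$ has finite support and $\beta<\beta_c$. Define
\[
\sigma(x)=\sum_vp(v)\,\tau^{\{0\}}(v,x).
\]
This is the expected number of open edges $(0,v)$ such that $v$ is joined to $x$ off $0$. Thus
\begin{equation}\label{sigma}
\sigma(0)=0,\qquad \tau\le\delta+\sigma,\qquad p\le\sigma\le p*\tau\le p+p*\sigma .
\end{equation}
We also recall that $\htau(k)=\E\big[|\C(0)|^{-1}|\sum_{x\in\C(0)}e^{ik\cdot x}|^2\big]>0$.

\subsection{The expansion}
A \emph{state} is a pair $(S,v)$ consisting of a finite set of vertices and a vertex.

\begin{lemma}\label{step}
There are weights $\mathcal M(S,v;S',w)\ge0$ such that, for every state $(S,v)$ and every $x$,
\begin{equation}\label{onestep}
\tau^S(v,x)=\tau(x-v)-\sum_{S',w}\mathcal M(S,v;S',w)\,\tau^{S'}(w,x).
\end{equation}
They vanish unless $w\in S\setminus S'$, and for all $w$ and $y$ they satisfy
\begin{align}
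\sum_{S'}\mathcal M(S,v;S',w)&\le\tau^{S\setminus\{w\}}(v,w),\label{M1}\\
\sum_{S'\ni y}\mathcal M(S,v;S',w)&\le\sum_z\tau^S(v,z)\,\sigma(w-z)\,\tau(y-z).\label{M2}
\end{align}
\end{lemma}

\begin{proof}
If $v\in S$, give weight $1$ to $(\emptyset,v)$ and weight $0$ to all other states.

Suppose $v\notin S$, and let $C$ be the cluster of $v$ in the complement of $S$. List the edges between $C$ and $S$ as $f_1,\dots,f_n$, following a fixed enumeration of all edges, and let $w_i$ be the endpoint of $f_i$ in $S$. Let $C_i$ be the cluster of $v$ after $f_i,\dots,f_n$ are declared closed. Then
\[
C=C_1\subset C_2\subset\dots\subset C_{n+1}=\C(v).
\]
We have $x\in C_{i+1}\setminus C_i$ exactly when $f_i$ is open, $w_i\notin C_i$, and $w_i$ is joined to $x$ off $C_i$.

Let $\mathcal M(S,v;S',w)$ be the probability that there is an $i$ with $f_i$ open, $w_i=w\notin C_i$ and $C_i=S'$. For each $w$ there is at most one index $i$ with $f_i$ open and $w_i=w\notin C_i$. The event defining $\mathcal M$ is determined by the edges that touch $S'$, so it is independent of connections off $S'$. This proves \eqref{onestep}.

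On this event there is an open path $\gamma$ from $v$ to $w$ whose other vertices all lie in $C$. The events for different $S'$ are disjoint, so \eqref{M1} follows. If moreover $y\in S'$, follow an open path inside $S'$ from $y$ to $v$ until it first meets $\gamma$, at a vertex $z$. Then $z\ne w$. The BK inequality and \eqref{sigma} give \eqref{M2}.
\end{proof}

To start the expansion, order the edges at $0$ by one of two opposite orders, chosen by a fair coin. Let $S_v$ be the cluster of $0$ after $(0,v)$ and all later edges at $0$ are declared closed. The telescoping argument above, with $C=\{0\}$, gives
\begin{equation}\label{start}
\tau(x)=\delta(x)+\sum_vp(v)\,\E\big[\tau^{S_v}(v,x)\big].
\end{equation}
Each other edge at $0$ precedes $(0,v)$ with probability $1/2$, so
\begin{equation}\label{half}
\prob(w\in S_v)\le\delta(w)+\tfrac12\sum_{v'\ne v}p(v')\tau^{\{0\}}(v',w)\le\delta(w)+\tfrac12\sigma(w).
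\end{equation}
Put $\nu_0(S,v)=p(v)\prob(S_v=S)$, $\nu_N=\nu_0\mathcal M^N$ and $\Pi_N(x)=\sum_S\nu_N(S,x)$. Iterating \eqref{onestep} in \eqref{start}, we find for every $n\ge1$ that
\begin{equation}\label{expansion}
\Big|\tau-\delta-\Big(p+\sum_{N=1}^{n-1}(-1)^N\Pi_N\Big)*\tau\Big|\le\Pi_n*\tau .
\end{equation}
Since $0\in S_v$, the bounds \eqref{M1} and \eqref{half} give
\begin{equation}\label{Pi1}
\Pi_1(0)\le\sum_vp(v)\tau(v)\le\|\sigma\|_2^2,\qquad
\Pi_1(x)\le\tfrac12\big(\sigma(x)^2-p(x)^2\big)\quad(x\ne0).
\end{equation}

Now let $N\ge2$, and denote the vertices of the successive states by $w_1,\dots,w_N=x$. Apply \eqref{M1} to the last step, noting that $w_N\ne w_{N-1}$. Apply \eqref{M2} to the earlier steps, which produces branch points $z_1,\dots,z_{N-1}$, and finish with \eqref{half}. The resulting diagram is a ladder. Its rails are $0,z_1,w_2,z_3,\dots,x$ and $0,w_1,z_2,w_3,\dots,x$, and its rungs join $z_i$ to $w_i$. Writing $a_i$ and $b_i$ for the increments of the two rails, we obtain
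\begin{equation}\label{ladder}
\Pi_N(x)\le\sum_{\substack{a_1+\dots+a_N=x\\ b_1+\dots+b_N=x}}\ \prod_{i=1}^Nf_i(a_i)g_i(b_i)\prod_{i=1}^{N-1}\sigma\Big(\sum_{j\le i}(a_j-b_j)\Big),
\end{equation}
where
\[
(f_1,g_1)=(\sigma,\delta+\sigma/2),\qquad f_i=g_i=\tau\quad(1<i<N),\qquad \{f_N,g_N\}=\{\sigma,\tau\}.
\]

\subsection{Bounding the ladder}
Suppose that $p_*,s,s_2,b,t$ are numbers such that, for all $y\ne0$,
\begin{equation}\label{params}
p(y)\le p_*,\quad \sigma(y)\le p(y)+s,\quad \sigma^{*2}(y)\le s_2,\quad \|\sigma\|_2^2\le b,\quad \|\sigma^{*3}\|_\infty\le t .
\end{equation}
Put $s_1=p_*+s$, and suppose that $T<1$ satisfies
\begin{equation}\label{T}
T\ge s_1+2s_2+t,\qquad T\ge2b+t,\qquad \sqrt T\ge\sqrt{s_1+s_2+t/4}+\tfrac12\sqrt t .
\end{equation}
Fix $k$ and write
\[
\phi(x)=1-\cos(k\cdot x),\qquad h=\sqrt\phi\,\sigma,\qquad H=\|h\|_2^2 .
\]
The function $\sqrt\phi$ is even and subadditive, and it vanishes at $0$.

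\begin{lemma}\label{ladderbound}
For $N\ge2$ we have $\|\Pi_N\|_1\le\frac12(s_1+s_2)T^{N-1}$ and $\sum_x\phi(x)\Pi_N(x)\le\frac12N^2T^{N-1}H$.
\end{lemma}

\begin{proof}
Let $G_i$ denote convolution by $f_i*g_i$, and let $\Sigma$ denote multiplication by $\sigma$. The sum over $x$ of the right side of \eqref{ladder} is $\langle\delta,G_1\Sigma G_2\Sigma\cdots\Sigma G_N\delta\rangle$. Set
\[
\alpha_i=\Sigma G_{i-1}\cdots\Sigma G_1\delta,\qquad \alpha'_j=\Sigma G_{j+1}\cdots\Sigma G_N\delta,\qquad \alpha_1=\alpha_N'=\delta .
\]
We have $\|\alpha_2\|_1\le b+t/2\le T/2$ and $\|\alpha'_{N-1}\|_1\le b+t\le T$. Since $\sigma(0)=0$, and $\sigma*\tau*\tau\le T$ away from $0$, induction gives
\begin{equation}\label{ends}
\|\alpha_i\|_1\le\tfrac12T^{i-1}\quad(i\ge2),\qquad \|\alpha'_j\|_1\le T^{N-j}.
\end{equation}
The first claim follows, because $\sigma*\tau\le s_1+s_2$ away from $0$.

For an even $f\ge0$, let $A_f$ be the operator $u\mapsto\sqrt\sigma\,(f*u)$ on $\ell^2(\Z^d)$. The Schur test for $A_fA_f^*$, with test function $\sqrt\sigma$, gives $\|A_f\|^2\le\sup_{y\ne0}(\sigma*f*f)(y)$. By \eqref{T},
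\begin{equation}\label{schur}
\|A_\tau\|,\ \|A_\sigma\|\le\sqrt T,\qquad \|A_{\delta+\sigma/2}\|+\|A_{\sigma/2}\|\le\sqrt T .
\end{equation}
Insert $\phi(x)\le\sum_{i,j}\sqrt{\phi(a_i)}\sqrt{\phi(b_j)}$ into \eqref{ladder}. A weighted line is at most $h$, and the weighted line $g_1$ equals $h/2$. There are three kinds of terms.

If $i=j$, use $\|h*h\|_\infty\le H$ and \eqref{ends}. The term is at most $\frac12T^{N-1}H$, also when $i=1$.

If $2\le i<j$, the part of the ladder between the weighted lines is the operator $A_{g_i}^*(A_\tau A_\tau^*)^{j-i-1}A_{f_j}$, whose norm is at most $T^{j-i}$. The term is therefore at most
\[
\|h*\alpha_i\|_2\,T^{j-i}\,\|h*\alpha_j'\|_2\le\tfrac12T^{N-1}H .
\]
The same holds with $i$ and $j$ exchanged.

For $j\ge2$, the terms $(1,j)$ and $(j,1)$ are bounded in the same way, with $A_{g_i}$ replaced by $A_{\delta+\sigma/2}$ and $A_{\sigma/2}$ respectively. By \eqref{schur} their sum is at most $T^{N-1}H$. Adding the $N^2$ terms completes the proof.
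\end{proof}

We may now let $n\to\infty$ in \eqref{expansion} to get
\begin{equation}\label{oz}
1/\htau=1-\widehat K,\qquad K=p+\Pi_{\rm even}-\Pi_{\rm odd},
\end{equation}
where $\Pi_{\rm even}$ and $\Pi_{\rm odd}$ are the sums of $\Pi_N$ over even $N\ge2$ and over odd $N$. Define
\[
\kappa_0=\frac{2T(1+T^2)}{(1-T^2)^3},\qquad \kappa_1=\frac{1+6T^2+T^4}{2(1-T^2)^3}.
\]
Summing Lemma \ref{ladderbound} over $N$ and using \eqref{Pi1} yields
\begin{equation}\label{evenodd}
\sum\phi\,\Pi_{\rm even}\le\kappa_0H,\qquad \sum\phi\,\Pi_{\rm odd}\le\kappa_1H-\tfrac12\sum\phi\,p^2 .
\end{equation}

\begin{lemma}\label{improve}
Let $\Delta=(1-b-s_1/2)^2-\kappa_0(s_1+s_2+t/3)$, and assume that $b+s_1/2<1$ and $\Delta>0$. Put
\[
\eta=\Big(\frac{\kappa_1}\Delta-\frac12\Big)p_*+\frac{\kappa_1}\Delta\Big(s+s_2+\frac t3\Big).
\]
Then
\[
\frac1{\htau(k)}\ge(1-\eta)\beta\lambda(k)\qquad\text{and}\qquad \beta\le1+\frac32b+\frac{(s_1+s_2)T^2}{2(1-T^2)} .
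\]
\end{lemma}

\begin{proof}
We first bound $\sum\phi\tau^2$. For even summable functions $f$ and $g$,
\[
\sum_x\phi(x)f(x)g(x)=\frac12\int\big(\widehat f(l+k)-\widehat f(l)\big)\big(\widehat g(l+k)-\widehat g(l)\big)\,dl .
\]
For $u,v>0$, the inequality $u^2+uv+v^2\ge3uv$ gives
\[
(u-v)^2\le\tfrac13(u^3-v^3)(v^{-1}-u^{-1}).
\]
Take $u=\htau(l+k)$ and $v=\htau(l)$. By \eqref{oz}, $v^{-1}-u^{-1}=\widehat K(l+k)-\widehat K(l)$. Therefore
\[
\sum\phi\,\tau^2\le\tfrac13\sum\phi\,K\,\tau^{*3}.
\]
Now $K\le p+\Pi_{\rm even}$, and $0\le\frac13\tau^{*3}(y)\le p(y)+s+s_2+t/3$ for $y\ne0$. Since $\sum\phi\,p=\beta\lambda(k)$, we obtain
\begin{equation}\label{sv}
\sum\phi\,\tau^2\le\sum\phi\,p^2+\beta\lambda(k)(s+s_2+t/3)+\kappa_0(s_1+s_2+t/3)H .
\end{equation}

Next we compare $\sigma$ with $\tau$. For $x\ne0$ let $n_x$ be the number of open edges $(0,v)$ with $v$ joined to $x$ off $0$. Then $\sigma(x)-\tau(x)=\E(n_x-1)_+\le\E\binom{n_x}2$. If two vertices are joined to $x$ off $0$, their paths merge at some $z\ne0$, so BK gives
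\[
\sigma(x)-\tau(x)\le\tfrac12\sum_z\sigma(z)^2\tau(x-z)\le\tfrac12\sigma(x)^2+\tfrac12(\sigma^2*\sigma)(x).
\]
We have $\sqrt\phi\,\sigma^2\le s_1h$ and $\sqrt\phi\,(\sigma^2*\sigma)\le(h\sigma)*\sigma+\sigma^2*h$. Each of the last two functions has $\ell^2$ norm at most $b\sqrt H$. Hence $(1-b-s_1/2)^2H\le\sum\phi\tau^2$. Together with \eqref{sv}, this shows that
\[
\Delta H\le\sum\phi\,p^2+\beta\lambda(k)(s+s_2+t/3).
\]
Since $\kappa_1/\Delta\ge1/2$ and $\sum\phi p^2\le p_*\beta\lambda(k)$, \eqref{evenodd} gives $\sum\phi\,\Pi_{\rm odd}\le\eta\beta\lambda(k)$. The first claim follows from
\[
1/\htau(k)=1/\chi+\sum\phi K\ge\beta\lambda(k)-\sum\phi\,\Pi_{\rm odd}.
\]
For the second, $\widehat K(0)<1$ gives $\beta\le1+\|\Pi_{\rm odd}\|_1$, and we apply \eqref{Pi1} and Lemma \ref{ladderbound}.
\end{proof}

\subsection{Closing the argument}
For $y\ne0$ let $D_y$ be the uniform distribution on the orbit of $y$ under the symmetries. Put
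\[
M_1=\sup_{y\ne0}\int(\hD_y)_+\frac{\hD^2}\lambda,\quad
M_2=\sup_{y\ne0}\int(\hD_y)_+\frac{\hD^2}{\lambda^2},\quad
V_2=\int\frac{\hD^2}{\lambda^2},\quad V_3=\int\frac{|\hD|^3}{\lambda^3}.
\]
We divide the kernels of Theorem \ref{ir} into three classes:
\begin{enumerate}
\item[I.] spread-out lattices with $d\ge7$ and $e_1+e_2+e_3\in\Omega$;
\item[II.] the other spread-out lattices with $d\ge7$;
\item[III.] all kernels with $d\ge14$.
\end{enumerate}
The following lemma is proved in Section \ref{sec:rw}.

\begin{lemma}\label{rw}
The following upper bounds hold.
\[
\begin{array}{c|ccccc}
 &\max D&M_1&M_2&V_2&V_3\\\hline
\rm I&1/378&0.0085&0.0273&0.0273&0.112\\
\rm II&1/98&0.0179&0.0362&0.0362&0.079\\
\rm III&1/28&0.0133&0.0194&0.0744&0.0354
\end{array}
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ir}]
We use a continuity argument, as in \cite{HS}. Let $A=1.15$. Let $\beta_0=1.08$ in classes I and II, and $\beta_0=1.16$ in class III. The map $\beta\mapsto\tau_\beta\in\ell^1$ is continuous on $[0,\beta_c)$. Hence so is $F(\beta)=\max_k\beta\lambda(k)\htau_\beta(k)$, and $F(0)=0$. We claim that
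\begin{equation}\label{boot}
F(\beta)\le A\ \text{ and }\ \beta\le\beta_0\qquad\Longrightarrow\qquad F(\beta)<A\ \text{ and }\ \beta<\beta_0 .
\end{equation}

Assume the left side, so that $0\le\beta\htau\le A/\lambda$. By \eqref{sigma}, $\sigma\le p*\tau$ and $\sigma-p\le p*p*\tau$. A symmetric summable function satisfies $f(y)=\int\hD_y\widehat f$. Therefore \eqref{params} holds as soon as
\[
p_*\ge\beta_0\max D,\quad s\ge\beta_0AM_1,\quad s_2\ge A^2M_2,\quad b\ge A^2V_2,\quad t\ge A^3V_3 .
\]
By Lemma \ref{rw} we may use the first five columns of the following table.
\[
\begin{array}{c|ccccc|ccc}
 &p_*&s&s_2&b&t&\Delta\ge&\eta\le&\beta\le\\\hline
\rm I&0.0029&0.0106&0.0362&0.0362&0.1710&0.842&0.110&1.057\\
\rm II&0.0111&0.0223&0.0479&0.0479&0.1202&0.791&0.129&1.075\\
\rm III&0.0415&0.0178&0.0257&0.0984&0.0539&0.689&0.110&1.151
\end{array}
\]
In every row $T=0.261$ satisfies \eqref{T}, and then $\kappa_0\le0.690$ and $\kappa_1\le0.874$. The last three columns record the output of Lemma \ref{improve}. Since $1/(1-0.129)<1.15$, this proves \eqref{boot}.

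By continuity, $F(\beta)<A$ and $\beta<\beta_0$ for all $\beta<\beta_c$, which gives \eqref{irbound}. It also gives $\tau^{*3}(0)\le1+3b+t\le1.35$. This bound passes to $\beta_c$, because $\tau_\beta(x)\uparrow\tau_{\beta_c}(x)$ as $\beta\uparrow\beta_c$.

Finally, let $d\ge14$, let $D$ have infinite support, and let $\beta<\beta_c$. Delete all edges longer than $R$. What remains is a subcritical model with a finitely supported kernel, so both bounds hold for it. As $R\to\infty$, its edge probabilities and its two-point function converge in $\ell^1$ to $p$ and $\tau$. Both bounds therefore hold for $D$, and we let $\beta\uparrow\beta_c$ as before.
\end{proof}

\section{Random walk integrals}\label{sec:rw}

In this section we prove Lemma \ref{rw}. Put
\[
\mu=\int\hD^2=\sum_xD(x)^2\le\max D,\qquad \psi_i(z)=\frac{z^4}{(1-z)^i},\qquad J_i=\int\psi_i(\hD).
\]
On $[-1,1)$ we have $\frac z{1-z}=z+\frac{z^2}{1-z}$ and $\frac{|z|^3}{(1-z)^3}\le\psi_3(z)+\frac{|z|^3}{(1-z)^2}$. The Minkowski and Cauchy--Schwarz inequalities then give
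\begin{equation}\label{reduce}
\begin{gathered}
\sqrt{V_2}\le\sqrt\mu+\sqrt{J_2},\qquad V_3\le J_3+\sqrt{J_2V_2},\\
M_2\le V_2,\qquad M_1\le\int\hD^2/\lambda\le\sqrt{\mu V_2}.
\end{gathered}
\end{equation}
Both $\psi_2$ and $\psi_3$ are convex on $[-1,1)$. Indeed, $\psi_2$ is the square of a nonnegative convex function, and $\psi_3''(z)=12z^2/(1-z)^5$.

\subsection{Comparison of orbits}
Let $X_j$ be the average of the cosines of $j$ independent uniform angles. Its law is symmetric, and $m_n(j)=\E X_j^n$ is the $n$-step return probability of simple random walk on $\Z^j$. In a product such as $X_2X_2X_3$, the factors are understood to be independent.

\begin{lemma}\label{orbit}
\begin{enumerate}
\item[(i)] Suppose $y$ has exactly $r$ nonzero coordinates, and $d=d_1+\dots+d_r$ with all $d_i\ge1$. Then $\int f(\hD_y)\le\E f(X_{d_1}\cdots X_{d_r})$ for every convex $f\ge0$.
\item[(ii)] For all $i,j,n\ge1$ we have $m_{2n}(j+1)\le m_{2n}(j)$ and $m_{2n}(i)\,m_{2n}(j)\le m_{2n}(i+j)$.
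\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $a_1,\dots,a_r$ be the nonzero coordinates of $y$. To place them uniformly at random, first split $\{1,\dots,d\}$ uniformly into blocks $B_i$ of sizes $d_i$, and then place $a_i$ uniformly in $B_i$. Thus $\hD_y(k)$ is the average over the splittings of
\[
\prod_{i=1}^r\frac1{d_i}\sum_{j\in B_i}\cos(a_ik_j).
\]
For a fixed splitting and uniform $k$, this product has the law of $X_{d_1}\cdots X_{d_r}$. Now apply Jensen's inequality.

(ii) The first inequality is again Jensen's, since $X_{j+1}$ is an average of $j+1$ variables distributed as $X_j$. For the second we use the classical formula
\[
m_{2n}(j)=4^{-n}\binom{2n}n c_j(n),
\]
where $c_j(n)$ is the probability that two independent uniform allocations of $n$ balls to $j$ boxes have the same occupation numbers. By Parseval's identity, $c_j(n)=\E|j^{-1}\sum_{l\le j}e^{\sqrt{-1}\,\theta_l}|^{2n}$ for independent uniform angles $\theta_l$. So $c_j(n)$ is nonincreasing in $n$.

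Let $q_l$ be the binomial probabilities with parameters $n$ and $\rho=i/(i+j)$. Then
\[
c_{i+j}(n)=\sum_lq_l^2\,c_i(l)\,c_j(n-l)\ge c_i(n)c_j(n)\sum_lq_l^2 .
\]
Finally, $\sum_lq_l^2=\E|\rho+(1-\rho)e^{\sqrt{-1}\,\theta}|^{2n}\ge\E\cos^{2n}(\theta/2)=4^{-n}\binom{2n}n$.
\end{proof}

For a symmetric random variable $Y$, the quantity $\E\psi_i(Y)$ is a nonnegative combination of the even moments of $Y$. By (ii), merging two blocks can only increase these moments. Choose the blocks in (i) to refine $(d)$, $(3,d-3)$ or $(2,2,d-4)$. We conclude that, for $d\ge7$ and $i=2,3$,
\begin{equation}\label{three}
\int\psi_i(\hD_y)\le
\begin{cases}
\E\psi_i(X_d)\le\E\psi_i(X_7)&\text{for every }y\ne0,\\
\E\psi_i(X_3X_4)&\text{if }r\ge2,\\
\E\psi_i(X_2X_2X_3)&\text{if }r\ge3.
\end{cases}
\end{equation}

We need the following upper bounds.
\begin{equation}\label{table}
\begin{array}{c|cccc}
Y&X_7&X_{14}&X_3X_4&X_2X_2X_3\\\hline
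\E\psi_2(Y)&0.063&0.007&0.012&0.006\\
\E\psi_3(Y)&0.46&0.0125&0.087&0.043
\end{array}
\end{equation}
\begin{equation}\label{table2}
\begin{array}{c|ccc}
 &i=1&i=2&i=3\\\hline
\E[X_7^6(1-X_7)^{-i}]&0.0083&0.032&0.355\\
\E[X_8^6(1-X_8)^{-i}]&0.0052&0.016&0.095
\end{array}
\end{equation}
Each entry involving a single $X_j$ is a linear combination of low moments and of the standard one-dimensional integrals
\[
\E(1-X_j)^{-i}=\frac1{(i-1)!}\int_0^\infty u^{i-1}e^{-u}I_0(u/j)^j\,du,\qquad i=1,2,3,
\]
where $I_0$ is the modified Bessel function. For $j=7$ their values are approximately $1.09391$, $1.3668$ and $2.358$. These integrals, for $j=7,8,14$, are the only numerical inputs not derived in this paper.

For the two products we use
\begin{equation}\label{lclt}
m_n(j)\le2\Big(\frac j{2\pi n}\Big)^{j/2}\qquad(j=2,3,4).
\end{equation}
The two sides are asymptotically equal along even $n$, so it suffices to check that $n^{j/2}m_{2n}(j)$ increases with $n$. For $j=2$ this holds because $\sqrt n\,4^{-n}\binom{2n}n$ increases. For $j=3,4$, the numbers $u_n=9^nc_3(n)$ and $u'_n=16^nc_4(n)$ satisfy the recurrences (see \cite{BNSW})
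\begin{align*}
n^2u_n&=(10n^2-10n+3)u_{n-1}-9(n-1)^2u_{n-2},\\
n^3u'_n&=2(2n-1)(5n^2-5n+2)u'_{n-1}-64(n-1)^3u'_{n-2}.
\end{align*}
In terms of $v_n=nc_3(n)$ and $v_n=n^2m_{2n}(4)$ respectively, each takes the form $v_n=\gamma_nv_{n-1}-\gamma_n'v_{n-2}$, with $\gamma'_n\ge0$ and $\gamma_n-\gamma'_n\ge1$ for $n\ge4$. In both cases $v_1\le v_2\le v_3$, so $v_n$ increases. This proves \eqref{lclt}.

Now $\E\psi_2(Y)=\sum(n-3)\E Y^n$ and $\E\psi_3(Y)=\sum\binom{n-2}2\E Y^n$, summed over even $n\ge4$. The moments are bounded as follows.
\[
\begin{array}{c|cccc}
 &n=4&n=6&n=8&n\ge10\\\hline
X_3X_4&0.002849&0.000779&0.000302&0.535\,n^{-7/2}\\
X_2X_2X_3&0.001374&0.000381&0.000149&0.268\,n^{-7/2}
\end{array}
\]
By convexity, the sums of $(n-3)n^{-7/2}$ and $\binom{n-2}2n^{-7/2}$ over even $n\ge10$ are at most half the corresponding integrals over $[9,\infty)$. They are thus at most $0.00988$ and $0.1383$. This gives the last two columns of \eqref{table}.

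\subsection{Class III}
Every kernel is a mixture of the $D_y$, and every orbit has at least $2d\ge28$ points. So $\max D\le1/28$, and convexity, \eqref{three} and \eqref{table} give $J_2\le0.007$ and $J_3\le0.0125$. By \eqref{reduce}, $V_2\le0.0744$ and $V_3\le0.0354$.

Let $a=\sqrt{m_2(14)m_4(14)}\le0.01149$. Lemma \ref{orbit} and the Cauchy--Schwarz inequality give $\int|\hD|^3\le a$. They also give $\int(\hD_y)_+^3\le a/2$, since the comparison variable is symmetric. By H\"older's inequality,
\[
M_1\le(a/2)^{1/3}a^{1/3}V_3^{1/3}\le0.0133,\qquad M_2\le(a/2)^{1/3}V_3^{2/3}\le0.0194 .
\]

\subsection{Class I}
For $r=1,2,3$, let $\ell_r\ge1$ be the number of points of $\Omega$ whose first $r$ coordinates are positive and whose other coordinates vanish. Then $\Omega$ has $n_r=2^r\binom dr\ell_r$ points with exactly $r$ nonzero coordinates. In particular $|\Omega|\ge14+84+280=378$.

The norm ball is convex and symmetric, so it contains the $\ell^1$ ball of radius $\ell_1$. Hence $\ell_2\ge\binom{\ell_1}2$. For the same reason, the maps
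\[
(a,b,0)\mapsto(a-1,b,1)\quad(a\ge2),\qquad (1,b,0)\mapsto(1,1,b-1)\quad(b\ge3)
\]
send points of $\Omega$ to points of $\Omega$. Together they are injective, so $\ell_3\ge\max(1,\ell_2-2)\ge\ell_2/3$. Treating $\ell_1\le2$ and $\ell_1\ge3$ separately, we get $\ell_1\le3\ell_3$ and
\[
\frac{n_2+n_3}{n_1}\ge\frac{6\ell_2+20\ell_3}{\ell_1}\ge\frac{38}3,\qquad
\frac{n_1+n_2}{n_3}\le\frac{\ell_1+6\ell_2}{20\ell_3}\le\frac{21}{20}.
\]
Thus $D$ gives mass at most $3/41$ to the coordinate axes, and at most $21/41$ to the points with one or two nonzero coordinates. By convexity, \eqref{three} and \eqref{table},
\begin{align*}
J_2&\le(3\cdot0.063+18\cdot0.012+20\cdot0.006)/41\le0.0129,\\
J_3&\le(3\cdot0.46+18\cdot0.087+20\cdot0.043)/41\le0.093 .
\end{align*}
With $\mu\le1/378$, the inequalities \eqref{reduce} give row I of Lemma \ref{rw}.

\subsection{Class II}
If $x\in\Z^d$ and $\|x\|_1\ge3$, then $e_1+e_2+e_3$ lies in the convex hull of the orbit of $x$. So in this class $\Omega$ consists of the orbits of $e_1$ and $e_1+e_2$, possibly together with that of $2e_1$. In particular $|\Omega|\ge2d^2\ge98$.

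Write $X=d^{-1}\sum_j\cos k_j$ and $Q=d^{-1}\sum_j\cos^2k_j\in[X^2,1]$. In the two cases,
\[
\hD=\frac{X+dX^2-Q}d\qquad\text{and}\qquad\hD=\frac{X+dX^2+Q-1}{d+1}.
\]
Hence $-0.15\le\hD\le\rho X+(1-\rho)X^2$, with $\rho=1/d$ or $\rho=1/(d+1)$. It follows that $\hD\le g(|X|)$, where $g(x)=x(1+6x)/7$. When $d=7$ and $X<0$ we also have $\hD\le\frac34X^2$.

The region $\{\hD\le1/7\}$ contributes at most $\frac1{49}(\frac76)^i\mu$ to $J_i$. For $i=1,2,3$ this is at most $0.0003$, $0.0003$ and $0.0004$. Outside this region $|X|>1/3$. For $1/3\le x<1$ and $i\le3$,
\begin{equation}\label{g}
\psi_i(g(x))\le\Big(\frac7{13}\Big)^i\frac{x^6}{(1-x)^i}.
\end{equation}
To see this, write $1-g(x)=(1-x)(7+6x)/7$. The function $(1+6x)^4x^{-2}(7+6x)^{-3}$ increases on $[1/3,1]$, because its derivative has the sign of $(3x-1)(7-6x)$. This gives the case $i=3$, and the other cases follow from $7+6x\le13$.

If $d\ge8$, apply \eqref{g} and \eqref{table2} on both $\{X>0\}$ and $\{X<0\}$. This gives $J_2\le0.0096$ and $J_3\le0.031$. Since $\mu\le1/128$, \eqref{reduce} gives $V_2\le0.035$, $M_1\le0.017$ and $V_3\le0.05$, which suffices.

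Let $d=7$. On $\{X>0\}$ we again use \eqref{g} and \eqref{table2}. The region $\{X<0,\ \hD>1/7\}$ contributes at most
\[
\frac{81}{512}\sum_{n\ge0}\binom{n+i-1}n\Big(\frac34\Big)^nm_{8+2n}(7).
\]
The moments $m_8(7),m_{10}(7),m_{12}(7)$ are at most $0.001742$, $0.000827$, $0.000444$, and all later ones are at most $0.000261$. So for $i=1,2,3$ this contribution is at most $0.0005$, $0.0011$ and $0.0032$. Adding the three regions,
\[
J_1\le0.0053,\qquad J_2\le0.0107,\qquad J_3\le0.0591 .
\]
Counting closed walks of length three gives $\int\hD^3=2184/98^3$ or $2730/112^3$, and both are below $0.00233$. Therefore
\[
M_1\le\int\frac{\hD^2}\lambda=\mu+\int\hD^3+J_1\le0.0179,\qquad
V_2=\mu+2\int\hD^3+2J_1+J_2\le0.0362 .
\]
Finally, \eqref{reduce} gives $M_2\le0.0362$ and $V_3\le0.079$. This completes the proof of Lemma \ref{rw}. \qed

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation models, \emph{Comm. Math. Phys.} 108 (1987), 489--526.

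\bibitem{AN} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Statist. Phys.} 36 (1984), 107--143.

\bibitem{AO} S. Alexander and R. Orbach, Density of states on fractals: ``fractons'', \emph{J. Physique Lett.} 43 (1982), 625--631.

\bibitem{BJKS} M. T. Barlow, A. A. J\'arai, T. Kumagai and G. Slade, Random walk on the incipient infinite cluster for oriented percolation in high dimensions, \emph{Comm. Math. Phys.} 278 (2008), 385--431.

\bibitem{BA} D. J. Barsky and M. Aizenman, Percolation critical exponents under the triangle condition, \emph{Ann. Probab.} 19 (1991), 1520--1536.

\bibitem{BK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} 22 (1985), 556--569.

\bibitem{BR} A. Blanc-Renaudie, Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior, arXiv:2609.20764.

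\bibitem{BNSW} J. M. Borwein, D. Nuyens, A. Straub and J. Wan, Some arithmetic properties of short random walk integrals, \emph{Ramanujan J.} 26 (2011), 109--132.

\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.

\bibitem{DP} H. Duminil-Copin and R. Panis, An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$, preprint (2024).

\bibitem{FH} R. Fitzner and R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, \emph{Electron. J. Probab.} 22 (2017), no. 43.

\bibitem{HKS} S. Handa, Y. Kamijima and A. Sakai, A survey on the lace expansion for the nearest-neighbor models on the BCC lattice, arXiv:1712.05573.

\bibitem{HS} T. Hara and G. Slade, Mean-field critical behaviour for percolation in high dimensions, \emph{Comm. Math. Phys.} 128 (1990), 333--391.

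\bibitem{HHH} M. Heydenreich, R. van der Hofstad and T. Hulshof, Random walk on the high-dimensional IIC, arXiv:1207.7230.

\bibitem{HJ} R. van der Hofstad and A. A. J\'arai, The incipient infinite cluster for high-dimensional unoriented percolation, \emph{J. Statist. Phys.} 114 (2004), 625--663.

\bibitem{KN} G. Kozma and A. Nachmias, The Alexander--Orbach conjecture holds in high dimensions, \emph{Invent. Math.} 178 (2009), 635--654; arXiv:0806.1442.

\end{thebibliography}

\end{document}
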